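\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Wo}{W^{1,2}_0}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Unbounded solutions in a cube and the Wiener criterion
for equations with constant complex coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract}.
We show that the Wiener criterion fails for second order strongly elliptic
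equations with constant complex coefficients in every dimension $n\ge3$.
In each bounded polyhedron, such as the cube in $\R^3$, some equation of this
kind has an unbounded finite energy solution with smooth data.
The order of the singularity can be arbitrarily close to the bound given by the
Sobolev inequality.
We also prove that the criterion does hold if the angle of the coefficient
matrix is at most $c/n$, and that this order in $n$ is optimal.}

\section{Introduction}

Let $A$ be a constant complex symmetric $n\times n$ matrix with positive definite
real part, $n\ge3$, and put $L=-\Div A\nabla$.
If $\Om\subset\R^n$ is bounded and open and $f\in C_0^\infty(\Om)$, then the
\emph{Dirichlet problem}
\begin{equation} \label{eq-DP}
Lu=f \quad\text{in }\Om, \qquad u\in\Wo(\Om),
\end{equation}
has a unique solution, and it is smooth in $\Om$.
Following Maz'ya~\cite{Ma02}, we call $x_0\in\partial\Om$ \emph{regular} for $L$
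if $u(x)\to0$ as $\Om\ni x\to x_0$, for every such $f$.

For the Laplacian, Wiener~\cite{Wi} proved that $x_0$ is regular exactly when
\begin{equation} \label{eq-W}
\int_0^1 \frac{\cp(\overline{B}(x_0,\rho)\setminus\Om)}{\rho^{n-2}}\,
\frac{d\rho}{\rho}=\infty,
\end{equation}
where $\cp$ is the Newtonian capacity.
Littman--Stampacchia--Weinberger~\cite{LSW} extended this to real measurable
coefficients.
Their proof uses the maximum principle, and it is a long-standing problem to
decide for which operators without a maximum principle the criterion survives,
see the survey by Maz'ya~\cite{Ma15}.
Positive results were obtained for certain higher order operators by
Maz'ya~\cite{Ma02}, and for the Lam\'e system in a range of parameters by
Luo--Maz'ya~\cite{LuMa}.

Scalar equations with constant complex coefficients form perhaps the simplest
class of this kind.
In the early 1980s, Maz'ya--Nazarov--Plamenevski\u\i~\cite{MNP82},~\cite{MNP83}
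found such equations with unbounded solutions in the exterior of a thin cone.
Their construction requires $n\ge5$.
Frehse~\cite{Fr} later gave unbounded solutions for all $n\ge3$, but with
variable coefficients that are discontinuous at the singular point.
To our knowledge, the cases $n=3$ and $n=4$ have remained open for constant
coefficients, and no example in a convex domain was known in any dimension.

The known three-dimensional results for related problems are positive.
Solutions of the Lam\'e system are continuous up to the boundary of every
Lipschitz domain in $\R^3$ by Dahlberg--Kenig~\cite{DK}, and corresponding results
for self-adjoint systems in cones can be found in
Kozlov--Maz'ya--Rossmann~\cite{KMR}.
Small complex perturbations of real coefficients also preserve H\"older
continuity, provided that the complement of $\Om$ is uniformly fat,
see B\"ohnlein--Ciani--Egert~\cite{BCE}.

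Here we settle the question in all dimensions $n\ge3$.
Write $x=(x',x_n)$. A \emph{pointed cone} is a set which, after a rotation, has the form
\begin{equation} \label{eq-cone}
K=\{x: x_n>0 \text{ and } x'/x_n\in D\},
\end{equation}
where $D\subset\R^{n-1}$ is nonempty, bounded and open.
We say that $x_0$ is a \emph{pointed vertex} of $\Om$ if $\Om-x_0$ coincides with
a pointed cone near the origin.
Every bounded polyhedron has such points, namely the vertices of its convex hull.
Condition~\eqref{eq-W} holds at every pointed vertex, since the complement
contains a half-ball there.

\begin{thm} \label{thm-main}
Let $x_0$ be a pointed vertex of a bounded open set $\Om\subset\R^n$, $n\ge3$,
and let $0<\gamma<(n-2)/2$.
Then there are an operator $L$ as above, $f\in C_0^\infty(\Om)$ and $c>0$
such that the solution of~\eqref{eq-DP} satisfies
\begin{equation} \label{eq-main}
\biggl(\frac1{\rho^{n}}\int_{\Om\cap B(x_0,\rho)}|u|^2\,dx\biggr)^{1/2}
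\ge c\rho^{-\gamma} \quad\text{for all small }\rho>0.
\end{equation}
In particular, $u$ is unbounded near $x_0$, and $x_0$ is not regular for $L$.
\end{thm}

The range of $\gamma$ is optimal, because $u\in L^{2n/(n-2)}(\Om)$ makes the
left-hand side of~\eqref{eq-main} equal to $o(\rho^{-(n-2)/2})$.

Hofmann--Mayboroda--McIntosh~\cite{HMM} deduced from Frehse's example that
the semigroup $e^{-tL}$ on $\R^n$, for variable complex coefficients, can fail to
be bounded on $L^p$ for any given $p$ outside the interval $[2n/(n+2),2n/(n-2)]$,
and that this interval is sharp.
The same failure occurs for constant coefficients on a cube.
We also get counterexamples to De Giorgi's theorem in which the coefficients take
only finitely many values.

\begin{cor} \label{cor-semi}
Let $\Om$ be as in Theorem~\ref{thm-main} and let $p\in[1,\infty]$ lie outside
$[2n/(n+2),2n/(n-2)]$.
Then there is an operator $L$ with constant coefficients whose Dirichlet
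semigroup $(e^{-tL})_{t>0}$ is not uniformly bounded on $L^p(\Om)$.
\end{cor}

\begin{cor} \label{cor-DG}
Let $n\ge3$ and $0<\gamma<(n-2)/2$.
There is a complex symmetric matrix function $A(x)$, which is constant with
positive definite real part on each orthant, such that $\Div A(x)\nabla u=0$ has a
nonzero weak solution $u\in W^{1,2}_{\rm loc}(\R^n)$, homogeneous of a degree
$\lambda\in\C$ with $\re\lambda<-\gamma$.
\end{cor}

The operators in these results are far from real. To quantify this, define the
\emph{angle} of $L$ as
\[
\theta(L)=\max_{0\ne\xi\in\R^n}|{\arg(A\xi\cdot\xi)}|\in[0,\pi/2).
\]
For small angles the Wiener criterion is valid in arbitrary open sets.

\begin{thm} \label{thm-small}
There is an absolute constant $c_0>0$ with the following property.
If $n\ge3$, $\theta(L)\le c_0/n$ and $\Om\subset\R^n$ is bounded and open, then
$x_0\in\partial\Om$ is regular for $L$ if and only if\/~\eqref{eq-W} holds.
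\end{thm}

Let $\theta_n$ be the supremum of all $\theta<\pi/2$ such that the Wiener criterion
is valid for every $L$ in $\R^n$ with $\theta(L)\le\theta$.
Our two theorems give
\[
c_0/n\le\theta_n<\pi/2 \quad\text{for all } n\ge3,
\]
while the thin cones of~\cite{MNP83} give $\theta_n\le\pi/(2(n-3))$ for $n\ge5$.
Thus $\theta_n$ is comparable to $1/n$. We do not determine its exact value.

The idea behind Theorem~\ref{thm-main} is to perturb a wave operator whose light
cone contains $K$.
On homogeneous functions in $K$ the wave equation reduces to an elliptic problem in $D$,
and it has solutions whose degree has real part exactly $-(n-2)/2$.
A small imaginary perturbation of the speed makes the operator elliptic and moves
these degrees only slightly off the critical line.
The use of operator pencils and dual singular solutions goes back to Kondrat'ev
and Maz'ya--Plamenevski\u\i, see~\cite{KMR}.
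For Theorem~\ref{thm-small} we follow Maz'ya's method of weighted
positivity~\cite{Ma02}; the new point is an estimate with the right dependence on $n$.

Section~\ref{sect-prel} contains notation and a duality lemma.
Theorem~\ref{thm-main} and its corollaries are proved in Section~\ref{sect-cones},
and Theorem~\ref{thm-small} in Section~\ref{sect-small}.
In Section~\ref{sect-sharp} we verify the upper bound for $\theta_n$.

\section{Preliminaries and a duality lemma}
\label{sect-prel}

Functions are complex-valued, the dot product is bilinear, and $B_\rho=B(0,\rho)$.
Functions in $\Wo(\Om)$ are extended by zero. Since $A$ is symmetric,
\begin{equation} \label{eq-sym}
\int_\Om vLu\,dx=\int_\Om A\nabla u\cdot\nabla v\,dx=\int_\Om uLv\,dx
\end{equation}
whenever $u,v\in\Wo(\Om)$ and $Lu,Lv\in L^2(\Om)$.

For a compact set $E$, the capacity $\cp(E)$ is the infimum of $\int|\nabla\psi|^2\,dx$
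over real $\psi\in C_0^\infty(\R^n)$ with $0\le\psi\le1$ and $\psi=1$ near $E$.
It is countably subadditive, and points have capacity zero.
For $x_0=0$, put
\begin{equation} \label{eq-cj}
E_j=\{x\notin\Om: 4^{-j}\le|x|\le4^{1-j}\}
\quad\text{and}\quad c_j=4^{j(n-2)}\cp(E_j).
\end{equation}
As is well known, \eqref{eq-W} is equivalent to $\sum_{j\ge1} c_j=\infty$ and is
invariant under invertible linear changes of variables.

\begin{deff}
Let $K$ be an open cone with vertex $0\in\partial K$.
A function $V\not\equiv0$ on $K$ is a \emph{homogeneous solution of degree}
$\mu\in\C$ if $LV=0$ in $K$, $V(tx)=t^\mu V(x)$ for $t>0$, and
$\chi V\in\Wo(K)$ for every $\chi\in C_0^\infty(\R^n\setminus\{0\})$.
\end{deff}

The following lemma converts a homogeneous solution of infinite energy into a lower
bound for a solution of~\eqref{eq-DP}.

\begin{lem} \label{lem-dual}
Let $\Om$ be bounded and open with $\Om\cap B_r=K\cap B_r$.
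Assume that $K$ carries a homogeneous solution $V$ of degree $\mu$, where
$\re\mu=-(n-2)/2-\sigma$ and $\sigma>0$.
Then there are $f\in C_0^\infty(\Om)$ and $c>0$ such that the solution
of~\eqref{eq-DP} satisfies
\[
\biggl(\frac1{\rho^{n}}\int_{B_\rho}|u|^2\,dx\biggr)^{1/2}
\ge c\rho^{\sigma-(n-2)/2} \quad\text{for all small }\rho>0.
\]
\end{lem}

\begin{proof}
Take $\eta\in C_0^\infty(B_r)$ with $\eta=1$ on $B_{r/2}$. In $\Om$ we have
\[
L(\eta V)=VL\eta-2A\nabla\eta\cdot\nabla V\in L^2(\Om).
\]
Let $w\in\Wo(\Om)$ solve $Lw=L(\eta V)$ and put $\zeta=\eta V-w$, so that $L\zeta=0$ in $\Om$.

Let $S_\rho=\Om\cap(B_{\rho}\setminus B_{\rho/2})$, $\rho<r/2$. By homogeneity,
\[
\|V\|_{L^2(S_\rho)}=C_1\rho^{1-\sigma}
\quad\text{and}\quad \|\nabla V\|_{L^2(S_\rho)}=C_2\rho^{-\sigma},
\]
with $C_1>0$. The H\"older and Sobolev inequalities give $\|w\|_{L^2(B_\rho)}\le C\rho$.
Hence $\zeta\not\equiv0$ and
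\begin{equation} \label{eq-zeta}
\rho^{-1}\|\zeta\|_{L^2(S_\rho)}+\|\nabla\zeta\|_{L^2(S_\rho)}\le C\rho^{-\sigma}.
\end{equation}
Fix $f\in C_0^\infty(\Om)$ with $\int f\zeta\,dx=1$, and let $u$ solve~\eqref{eq-DP}.
Let $\chi$ be smooth, $\chi=0$ on $B_{1/2}$ and $\chi=1$ outside $B_1$, and put
$\chi_\rho(x)=\chi(x/\rho)$. Then $\chi_\rho\zeta\in\Wo(\Om)$.
If $\rho$ is so small that $f=0$ in $B_\rho$, then \eqref{eq-sym} and~\eqref{eq-zeta} yield
\[
1=\int_\Om \chi_\rho\zeta Lu\,dx
=\int_{S_\rho}u(\zeta L\chi_\rho-2A\nabla\chi_\rho\cdot\nabla\zeta)\,dx
\le C\rho^{-1-\sigma}\|u\|_{L^2(B_\rho)}.\qedhere
\]
\end{proof}

\section{Singular solutions in pointed cones}
\label{sect-cones}

Theorem~\ref{thm-main} will follow from Lemma~\ref{lem-dual} and the next result.
The Laplacian in $x'$ is denoted by $\Delta'$.

\begin{prop} \label{prop-cone}
Let $K$ be as in~\eqref{eq-cone} and $\eps>0$.
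Then there are $\theta\in(0,\pi/2)$, $b>0$ and $s\in\C$ with $0<\re s<\eps$, such that
\[
L=-e^{i\theta}\Delta'-be^{-i\theta}\partial_n^2
\]
has homogeneous solutions in $K$ of both degrees $-(n-2)/2\pm s$.
\end{prop}

\begin{proof}
\emph{Step 1. Reduction to $D$.}
For $z,s\in\C$, let $\lambda=s-(n-2)/2$ and
\begin{equation} \label{eq-ansatz}
U(x)=x_n^\lambda v(y), \quad\text{where } y=x'/x_n\in D.
\end{equation}
Then $\Delta'U=x_n^{\lambda-2}\Delta v$ and
$\partial_n^2U=x_n^{\lambda-2}(y\cdot\nabla-\lambda+1)(y\cdot\nabla-\lambda)v$.
The operator $T=y\cdot\nabla+(n-1)/2$ is antisymmetric on $C_0^\infty(D)$,
and $y\cdot\nabla-\lambda=T-s-\frac12$. Therefore
\begin{equation} \label{eq-red}
(-\Delta'+z\partial_n^2)U=x_n^{\lambda-2}M(z,s)v, \qquad
M(z,s)=-\Delta+z\bigl((T-s)^2-\tfrac14\bigr).
\end{equation}
We regard $M(z,s)$ as a bounded operator from $H=\Wo(D)$ to its dual, given by the
bilinear form
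\[
\langle M(z,s)v,w\rangle=\int_D\bigl(\nabla v\cdot\nabla w
 -z\,(Tv-sv)(Tw+sw)-\tfrac14 zvw\bigr)\,dy.
\]
It is a polynomial in $(z,s)$, and its transpose is $M(z,-s)$.
With $\|\cdot\|$ the norm in $L^2(D)$, we have for real $\tau$,
\begin{equation} \label{eq-axis}
\langle M(z,i\tau)v,\bar v\rangle
=\|\nabla v\|^2-z\bigl(\|Tv-i\tau v\|^2+\tfrac14\|v\|^2\bigr).
\end{equation}

Since $D$ is bounded, the Poincar\'e inequality allows us to fix $z_0>0$ such that
\[
z_0\bigl(\|Tv\|^2+\tfrac14\|v\|^2\bigr)\le\tfrac14\|\nabla v\|^2 \quad\text{for all } v\in H.
\]
For $|z|\le2z_0$, the operator $M(z,0)$ is then invertible by the Lax--Milgram lemma.
The difference $M(z,s)-M(z,0)=z(s^2-2sT)$ maps $H$ boundedly into $L^2(D)$, and
hence compactly into the dual of $H$.
So for $|z|\le 2z_0$ and all $s$, the operator $M(z,s)$ is invertible if and only if it is injective.
Moreover, by the analytic Fredholm theorem, $M(z_0,s)$ is invertible for all $s$
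outside a discrete set.

\emph{Step 2. The wave operator.}
By~\eqref{eq-axis}, $h_\tau(v)=\langle M(z_0,i\tau)v,\bar v\rangle$ is a Hermitian
form on $H$. It depends continuously on $\tau\in\R$ in norm, and $h_0$ is coercive.
For fixed $v\ne0$ we have $h_\tau(v)\to-\infty$ as $\tau\to\infty$. Hence
\[
\tau_0=\sup\{\tau\ge0: h_t\ge0 \text{ on $H$ for all } 0\le t\le\tau\}
\]
is finite, and $h_{\tau_0}\ge0$.
A nonnegative Hermitian form whose operator is invertible is coercive, and
coercivity persists under small perturbations.
By the maximality of $\tau_0$, the operator $M(z_0,i\tau_0)$ is thus not invertible.

\emph{Step 3. Perturbation.}
Choose $0<\delta<\eps$ so that $M(z_0,s)$ is invertible on the circle $|s-i\tau_0|=\delta$.
There is $C_0$ such that $\|M(z,s)^{-1}\|\le C_0$ on this circle for all $z$ near $z_0$.
Fix such a $z$ with $|z|\le2z_0$, $\im z>0$ and
\[
\|M(z,i\tau_0)-M(z_0,i\tau_0)\|<1/C_0.
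\]
If $M(z,s)$ were invertible throughout the disc $|s-i\tau_0|\le\delta$, then its inverse
would be holomorphic in $s$, and the maximum principle would give
$\|M(z,i\tau_0)^{-1}\|\le C_0$.
A Neumann series would then invert $M(z_0,i\tau_0)$, contradicting Step~2.

So $M(z,s)$ is not invertible for some $s$ with $|{\re s}|<\eps$, and neither is its
transpose $M(z,-s)$. By Step~1 both have nontrivial kernels.
Since $\im z\ne0$, the imaginary part of~\eqref{eq-axis} vanishes only for $v=0$.
Thus $\re s\ne0$, and after replacing $s$ by $-s$ if necessary, $0<\re s<\eps$.

\emph{Step 4. Conclusion.}
Write $z=be^{i(\pi-2\theta)}$ with $b>0$ and $0<\theta<\pi/2$. Then
\[
e^{i\theta}(-\Delta'+z\partial_n^2)=-e^{i\theta}\Delta'-be^{-i\theta}\partial_n^2=L.
\]
By~\eqref{eq-red}, nonzero elements $v$ of the two kernels give solutions~\eqref{eq-ansatz}
of $LU=0$ with degrees $-(n-2)/2\pm s$.
Finally, let $\chi\in C_0^\infty(\R^n\setminus\{0\})$.
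As $x_n$ is comparable to $|x|$ in $K$, the map $v\mapsto\chi U$ is bounded from $H$ to
$W^{1,2}(K)$ and takes $C_0^\infty(D)$ into $C_0^\infty(K)$.
Hence $\chi U\in\Wo(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
We may assume that $x_0=0$ and that $\Om$ coincides near $0$ with the cone~\eqref{eq-cone}.
Use Proposition~\ref{prop-cone} with $\eps=(n-2)/2-\gamma$, and apply
Lemma~\ref{lem-dual} to the solution of degree $-(n-2)/2-s$.
Since $\re s-(n-2)/2<-\gamma$, we obtain~\eqref{eq-main}.
\end{proof}

For circular cones in $\R^4$ the singular solutions are elementary.

\begin{example}
Let $K=\{x\in\R^4:|x'|<x_4\}$, $a=\tanh\frac12(3+i)$ and $s=\pi(1+3i)/5$.
Then $0<\re a<1$ and $\im a>0$. With principal branches, put
\[
U(x)=\frac{(x_4+a|x'|)^s-(x_4-a|x'|)^s}{|x'|}.
\]
This function is smooth in $K$ and solves $\Delta'U-a^2\partial_4^2U=0$.
As $a^2$ is not real, the equation is strongly elliptic after multiplication by a constant.
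Since $\log(1+a)-\log(1-a)=3+i$ and $s(3+i)=2\pi i$, we have $U=0$ on $\partial K\setminus\{0\}$.
The degree $s-1$ has real part $\pi/5-1\in(-1,0)$, so $U$ is unbounded and has
finite energy near the vertex.
\end{example}

\begin{proof}[Proof of Corollary~\ref{cor-semi}]
By~\eqref{eq-sym}, $e^{-tL}$ is its own transpose, so it suffices to treat $p>2n/(n-2)$.
Fix $q$ with $2n/(n-2)<q<p$, and take $L$, $f$ and $u$ from Theorem~\ref{thm-main}
with $\gamma=n/q$.
If $u\in L^q(\Om)$, then H\"older's inequality makes the left-hand side
of~\eqref{eq-main} equal to $o(\rho^{-\gamma})$. Hence $u\notin L^q(\Om)$.

The norm of $e^{-tL}$ on $L^2(\Om)$ decays exponentially, by the Poincar\'e inequality.
If the semigroup were uniformly bounded on $L^p(\Om)$, then its norm on $L^q(\Om)$ would
decay exponentially by interpolation.
This would give $u=\int_0^\infty e^{-tL}f\,dt\in L^q(\Om)$, a contradiction.
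\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-DG}]
As in~\cite{MNP82}, we move the singularity to the interior by reflection.
The orthant $K=(0,\infty)^n$ is a pointed cone.
Proposition~\ref{prop-cone} gives a constant matrix $A$ and a homogeneous solution $U$ in $K$
of degree $\lambda$, where $-(n-2)/2<\re\lambda<-\gamma$.
The lower bound on $\re\lambda$ shows that, for $\eta\in C_0^\infty(\R^n)$ and
$\chi_\rho$ as in Lemma~\ref{lem-dual}, $\chi_\rho\eta U\to\eta U$ in $W^{1,2}(K)$ as $\rho\to0$.
Thus $\eta U\in\Wo(K)$.

For each diagonal matrix $S$ with diagonal entries $\pm1$, define
\[
A(x)=SAS \quad\text{and}\quad u(x)=(\det S)\,U(Sx) \quad\text{for } x\in SK.
\]
Then $u\in W^{1,2}_{\rm loc}(\R^n)$. For $\varphi\in C_0^\infty(\R^n)$, a change of variables gives
\[
\int_{\R^n}A(x)\nabla u\cdot\nabla\varphi\,dx=\int_KA\nabla U\cdot\nabla\psi\,dx,
\quad\text{where }\psi(x)=\sum_S(\det S)\,\varphi(Sx).
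\]
The function $\psi$ is smooth, compactly supported and odd in each variable.
It therefore belongs to $\Wo(K)$, and the last integral vanishes.
\end{proof}

\section{The Wiener criterion for small angles}
\label{sect-small}

We now prove Theorem~\ref{thm-small}.
After a translation and a real linear change of variables, $x_0=0$ and $A$ is diagonal with entries
$a_j=1+it_j$, where $|t_j|\le\tau:=\tan\theta(L)$.
The hypothesis means that $n\tau$ is less than a small absolute constant.

Let $\langle\,\cdot\,\rangle$ denote the mean value over the unit sphere, $\kappa_n$ the area
of the sphere, and $\Gamma(x)=|x|^{2-n}/((n-2)\kappa_n)$. For $|\om|=1$ put
\[
Q(\om)=\sum_{j=1}^n\frac{\om_j^2}{a_j}=1+\sum_{j=1}^n b_j\om_j^2, \qquad
h=\frac{Q^{1-n/2}}{\langle Q^{-n/2}\rangle}, \qquad
k=\frac{Q^{-n/2}}{\langle Q^{-n/2}\rangle},
\]
where $|b_j|\le\tau$. Differentiation shows that $F(x)=\Gamma(x)h(x/|x|)$ satisfies
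\begin{equation} \label{eq-flux}
A\nabla F=-k\Bigl(\frac x{|x|}\Bigr)\frac{x}{\kappa_n|x|^n}.
\end{equation}
Since $\langle k\rangle=1$, it follows that $F$ is a fundamental solution of $L$.

Fix $0\le\varphi\in C_0^\infty(B_1)$ with integral $1$, and let
$\varphi_\eps(x)=\eps^{-n}\varphi(x/\eps)$, $F_\eps=F*\varphi_\eps$ and
$\Gamma_\eps=\Gamma*\varphi_\eps$. With constants independent of $\eps$,
\begin{equation} \label{eq-Feps}
|F_\eps(x)|+(\eps+|x|)|\nabla F_\eps(x)|\le C(\eps+|x|)^{2-n}\le C'\Gamma_\eps(x).
\end{equation}
Let $\mathcal D$ be the completion of $C_0^\infty(\R^n)$ in the norm $\|\nabla u\|_{L^2}$.
Then $F_\eps\in\mathcal D$, and multiplication by $F_\eps$ is bounded on $\mathcal D$ by
Hardy's inequality.

\begin{lem} \label{lem-pos}
If $n\tau$ is less than a small absolute constant, then for all $u\in\mathcal D$ and $\eps>0$,
\begin{equation} \label{eq-pos}
\re\int A\nabla u\cdot\nabla(\bar uF_\eps)\,dx
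\ge\frac12\int|u|^2\varphi_\eps\,dx+\frac12\int|\nabla u|^2\Gamma_\eps\,dx.
\end{equation}
\end{lem}

\begin{proof}
In this proof $C$ denotes absolute constants, $\|g\|^2=\langle|g|^2\rangle$, and
$\nabla_\om$ is the gradient on the sphere. We first show that
\begin{equation} \label{eq-k}
\|(k-1)v\|\le C\tau\|\nabla_\om v\| \quad\text{if } \langle v\rangle=0.
\end{equation}
The function $X=Q-\langle Q\rangle$ is a spherical harmonic of degree two, so
$-\Delta_\om X=2nX$. Also $|\nabla_\om X|\le2\tau$, and hence $\|X\|^2\le2\tau^2/n$.
Integration by parts and Young's inequality give
\begin{align*}
2n\|Xv\|^2=\langle\nabla_\om X\cdot\nabla_\om(\overline X|v|^2)\rangle
&\le4\tau^2\|v\|^2+4\tau\|Xv\|\,\|\nabla_\om v\|\\
&\le4\tau^2\|v\|^2+n\|Xv\|^2+\frac{4\tau^2}n\|\nabla_\om v\|^2.
\end{align*}
Since $(n-1)\|v\|^2\le\|\nabla_\om v\|^2$, we conclude that
\[
\|Xv\|+\|X\|\,\|v\|\le\frac{C\tau}n\|\nabla_\om v\|.
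\]
On the disc $|Q-1|\le\tau$, the powers $Q^{-n/2}$ and $Q^{1-n/2}$ have derivatives bounded by $Cn$.
Thus $|h-1|\le Cn\tau$ and $|k(\om)-k(\om')|\le Cn|X(\om)-X(\om')|$.
Averaging over $\om'$ gives $|k-1|\le Cn(|X|+\|X\|)$, and~\eqref{eq-k} follows.

Now let $u\in C_0^\infty(\R^n)$ and write $x=e^t\om$. Put
\[
I=\int|\nabla u|^2\Gamma\,dx
=\frac1{n-2}\int_{\R}(\|u_t\|^2+\|\nabla_\om u\|^2)\,dt.
\]
By~\eqref{eq-flux},
\[
\int A\nabla u\cdot\nabla(\bar uF)\,dx
=\int FA\nabla u\cdot\nabla\bar u\,dx-\int_\R\langle\bar uu_t\rangle\,dt
 -\int_\R\langle(k-1)\bar uu_t\rangle\,dt.
\]
The first term on the right has real part at least $(1-Cn\tau)I$, and the second,
with its sign, has real part $\frac12|u(0)|^2$.
For the third, write $u=m+v$ with $m(t)=\langle u\rangle$.
We use $\langle k-1\rangle=0$ and integrate by parts in $t$, noting that $v\to0$ as $t\to\pm\infty$:
\[
\int_\R\langle(k-1)\bar uu_t\rangle\,dt
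=\int_\R\bigl(\langle(k-1)\bar vu_t\rangle-\bar m_t\langle(k-1)v\rangle\bigr)\,dt.
\]
As $|m_t|\le\|u_t\|$, estimate~\eqref{eq-k} bounds the modulus of this by
$C\tau\int\|u_t\|\,\|\nabla_\om u\|\,dt\le Cn\tau I$. For small $n\tau$ we thus have
\[
\re\int A\nabla u\cdot\nabla(\bar uF)\,dx\ge\tfrac12|u(0)|^2+\tfrac12I.
\]
Moving the pole to $y$ and integrating against $\varphi_\eps(y)\,dy$ gives~\eqref{eq-pos}
for $u\in C_0^\infty(\R^n)$. The general case follows by density.
\end{proof}

In the rest of this section the constants may depend on $n$.
Let $R_\rho=B_{4\rho}\setminus\overline B_\rho$.

\begin{lem} \label{lem-local}
If $u\in\Wo(\Om)$ and $Lu=0$ in $\Om\cap B_{4\rho}$, then
\[
\Phi(\rho):=\sup_{\Om\cap B_\rho}|u|^2+\int_{B_\rho}|\nabla u|^2\Gamma\,dx
\le\frac C{\rho^{n}}\int_{R_\rho}|u|^2\,dx.
\]
\end{lem}

\begin{proof}
Let $y\in B_\rho$ and $G=F_\eps(\,\cdot-y)$.
Let $\eta\in C_0^\infty(B_{3\rho})$ be real, with $\eta=1$ on $B_{2\rho}$ and $|\nabla\eta|\le C/\rho$.
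We have
\[
A\nabla(\eta u)\cdot\nabla(\eta\bar uG)
=A\nabla u\cdot\nabla(\eta^2\bar uG)+uA\nabla\eta\cdot\nabla(\eta\bar uG)
 -\eta\bar uGA\nabla u\cdot\nabla\eta.
\]
The first term on the right has integral zero by the equation.
By~\eqref{eq-Feps}, the integrals of the other two are bounded in modulus by
\[
C\rho^{2-n}\int_{B_{3\rho}\setminus B_{2\rho}}(\rho^{-2}|u|^2+|\nabla u|^2)\,dx
\le C\rho^{-n}\int_{R_\rho}|u|^2\,dx,
\]
where the last step is the Caccioppoli inequality.
Apply Lemma~\ref{lem-pos}, translated to $y$, to $\eta u$ and let $\eps\to0$.
For $y\in\Om$ this bounds $|u(y)|^2$. For $y=0$ it bounds the weighted energy, by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-small}]
\emph{Sufficiency.}
Let $\rho_j=4^{-j}$, and let $E_j$ and $c_j$ be as in~\eqref{eq-cj}.
We use Maz'ya's capacitary Poincar\'e inequality in the form
\begin{equation} \label{eq-capP}
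\frac{c_j}{\rho_j^{n}}\int_{R_{\rho_j}}|u|^2\,dx
\le C\int_{R_{\rho_j}}|\nabla u|^2\Gamma\,dx, \quad u\in\Wo(\Om).
\end{equation}
To verify it, we may take $u\in C_0^\infty(\Om)$. Let $m$ be its mean over $R_{\rho_j}$.
The function $u-m$ on $R_{\rho_j}$ has a compactly supported Lipschitz extension with
comparable energy, and it equals $-m$ on $E_j$.
Hence $|m|^2\cp(E_j)\le C\int_{R_{\rho_j}}|\nabla u|^2\,dx$.
Together with $c_j\le C$ and the usual Poincar\'e inequality, this gives~\eqref{eq-capP}.

Let $u$ solve~\eqref{eq-DP}, and choose $J$ so that $f=0$ in $B_{16\rho_J}$.
Lemma~\ref{lem-local} and~\eqref{eq-capP} yield
\[
\sum_{j\ge J}c_j\Phi(\rho_j)\le C\int_{B_{4\rho_J}}|\nabla u|^2\Gamma\,dx
\le C\Phi(4\rho_J)<\infty.
\]
If $\sum c_j=\infty$, then the monotone function $\Phi$ tends to $0$ as $\rho\to0$.
So the origin is regular.

\emph{Necessity.}
Assume that $\sum c_j<\infty$. Given a small $\delta>0$, choose $J$ with $\sum_{j\ge J}c_j<\delta$,
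and put $r=4\rho_J$ and $E=\overline B_r\setminus\Om$.
Let $\mathcal D_E$ be the closure of $C_0^\infty(\R^n\setminus E)$ in $\mathcal D$, and let
$\psi\in C_0^\infty(\R^n)$ be real with $\psi=1$ near $E$.
The Lax--Milgram lemma provides $U\in\psi+\mathcal D_E$ such that
\begin{equation} \label{eq-pot}
\int A\nabla U\cdot\nabla w\,dx=0 \quad\text{for all } w\in\mathcal D_E.
\end{equation}
We claim that $m_\eps=\int U\varphi_\eps\,dx$ satisfies $|m_\eps|\le C\delta$
for $\eps=\rho_N$, $N\ge J$.

The set $E$ is the union of $E_J,\ldots,E_N$ and $E_*=\overline B_\eps\setminus\Om$.
By subadditivity, $\cp(E_*)\le\eps^{n-2}\delta$.
For each of these sets take an almost optimal test function for its capacity.
Multiply it by a standard cutoff function, equal to $1$ near the set and supported where
$\eps+|x|$ is comparable to $\rho_j$ (to $\eps$ in the case of $E_*$).
The maximum $W$ of these finitely many products is Lipschitz, compactly supported
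and equal to $1$ near $E$.
Hardy's inequality, applied to each test function, gives
\[
\int\Bigl(|\nabla W|^2+\frac{W^2}{(\eps+|x|)^2}\Bigr)(\eps+|x|)^{2-n}\,dx\le C\delta.
\]
By~\eqref{eq-Feps}, it follows that $\int|\nabla(WF_\eps)|^2\Gamma_\eps^{-1}\,dx\le C\delta$.

Both $(\overline U-1)F_\eps$ and $(W-1)F_\eps$ belong to $\mathcal D_E$.
Since $LF_\eps=\varphi_\eps$, we obtain from~\eqref{eq-pot} that
\[
m_\eps=\int A\nabla U\cdot\nabla F_\eps\,dx
=\int A\nabla U\cdot\nabla(\overline UF_\eps)\,dx
=\int A\nabla U\cdot\nabla(WF_\eps)\,dx.
\]
The second integral and Lemma~\ref{lem-pos} show that
$\int|\nabla U|^2\Gamma_\eps\,dx\le2|m_\eps|$.
The third integral and the Cauchy--Schwarz inequality then give
$|m_\eps|\le C(|m_\eps|\delta)^{1/2}$, which proves the claim.
Fix $\delta$ so that $|m_\eps|\le\frac12$ for all these $\eps$.

Take $\eta\in C_0^\infty(B_r)$ with $\eta=1$ on $B_{r/2}$. Then
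\[
u_0=\eta(1-U)=\eta(1-\psi)+\eta(\psi-U)\in\Wo(\Om),
\]
and $Lu_0=g$ in $\Om$, where $g\in L^2(\Om)$ vanishes in $B_{r/2}$.
Approximate $g$ in $L^2(\Om)$ by $f\in C_0^\infty(\Om\setminus\overline B_{r/2})$,
and let $u$ solve~\eqref{eq-DP}.
If the approximation is close enough, then Lemma~\ref{lem-local} gives
$|u-u_0|\le\frac14$ in $\Om\cap B_{r/8}$. Consequently,
\[
\biggl|\int u\varphi_\eps\,dx\biggr|\ge|1-m_\eps|-\tfrac14\ge\tfrac14
\]
for arbitrarily small $\eps$. Thus $u$ does not tend to $0$ at the origin.
\end{proof}

\section{Sharpness of the bound on the angle}
\label{sect-sharp}

The factor $1/n$ in Theorem~\ref{thm-small} cannot be replaced by anything of larger order.
This is seen from the example of Maz'ya--Nazarov--Plamenevski\u\i~\cite{MNP82},~\cite{MNP83}.
We include a short derivation in order to display the dependence on the angle.

\begin{example}
Let $n\ge5$ and choose $\theta<\pi/2$ with $\pi/2<(n-3)\theta<3\pi/2$. Put
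\[
L=-e^{i\theta}\Delta'-e^{-i\theta}\partial_n^2, \qquad a=e^{-i\theta}, \qquad
F_0(x)=(|x'|^2+a^{-2}x_n^2)^{1-n/2}.
\]
Then $\theta(L)=\theta$ and $LF_0=0$ away from the origin. For $0<\re\nu<1$, the function
\[
V(x)=\int_0^\infty t^{\nu-1}F_0(x+te_n)\,dt
\]
is a smooth solution outside the closed negative $x_n$-axis, homogeneous of degree $\nu+2-n$.
It is nontrivial, since $V(e_n)$ is $a^{n-2}$ times a value of the beta function.

Let $K$ be the complement of the thin cone $\{x:x_n\le0,\ |x'|\le\eps|x_n|\}$.
By symmetry and homogeneity, $V$ vanishes on $\partial K\setminus\{0\}$ if
\[
G_\eps(\nu):=\nu\int_0^\infty t^{\nu-1}\bigl(\eps^2+a^{-2}(t-1)^2\bigr)^{1-n/2}\,dt=0.
\]
Write $\nu=\eps^{n-3}w$, with $w$ in a compact subset of the half-plane $\re w>0$, and let $\eps\to0$.
On $[0,\frac12]$ the last factor of the integrand is uniformly Lipschitz, so this interval
contributes $a^{n-2}+o(1)$.
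On $[\frac12,\infty)$ we substitute $t=1+\eps\xi$. By dominated convergence, the contribution tends to
\[
w\int_\R(1+a^{-2}\xi^2)^{1-n/2}\,d\xi=wa\beta_n,
\quad\text{where }\beta_n=\int_\R(1+\xi^2)^{1-n/2}\,d\xi.
\]
Here the identity is clear for $a>0$ and extends analytically to $\re a>0$.

Thus $G_\eps(\eps^{n-3}w)\to a^{n-2}+a\beta_nw$ locally uniformly in $\re w>0$.
The limit vanishes at $w=-a^{n-3}/\beta_n$, which has positive real part by the choice of $\theta$.
Hurwitz's theorem gives, for small $\eps$, a zero $\nu$ of $G_\eps$ with $0<\re\nu<1$.
Lemma~\ref{lem-dual}, with $\sigma=(n-2)/2-\re\nu$, now yields an unbounded solution
of~\eqref{eq-DP} near the vertex of $\Om=K\cap B_1$.
Condition~\eqref{eq-W} holds there, since the complement of $\Om$ contains a solid cone.
Letting $\theta$ decrease to $\pi/(2(n-3))$, we obtain $\theta_n\le\pi/(2(n-3))$.
\end{example}

\end{document}
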